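\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Finite time blowup and boundedness problems for the Zakharov system}
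\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Zakharov system in dimensions two, three and four. Radial solutions with negative energy, and more generally those in the unstable component $PW_{-}$ of the potential well, are known either to blow up in a finite time or to grow up at infinity. We exclude the second possibility and bound the lifespan in terms of the mass and the energy. In particular, finite time collapse occurs in the physical dimension three. In the plane, invariance under a finite group of rotations can replace radial symmetry. In dimension three we also show that every global radial solution, of any energy, is bounded in the energy space.
\end{abstract}

\section{Introduction}
The subject of this paper is the Cauchy problem for the Zakharov system
\begin{equation}\label{Z}
\left\{
\begin{aligned}
&i\partial_t u+\Delta u=nu,\\
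&\partial_t n+\dv v=0,\\
&\partial_t v+\nabla(n+|u|^2)=0,
\end{aligned}
\right.
\qquad (x,t)\in\R^d\times\R,\quad d\in\{2,3,4\},
\end{equation}
where $u$ is complex-valued, $n$ is real-valued and $v$ is a real curl-free vector field. Elimination of $v$ gives $\partial_t^2n-\Delta n=\Delta|u|^2$; the speed of sound has been made equal to one by scaling. Zakharov \cite{Z} introduced such a system to describe the collapse of Langmuir waves in a three-dimensional plasma (see also \cite{SS}). We write $U=(u,n,v)$ and take the datum $U(0)=U_0$ in the energy space
\[
\cE:=H^1(\R^d;\mathbb{C})\times L^2(\R^d;\R)\times\{v\in L^2(\R^d;\R^d)\mid \operatorname{curl}v=0\}.
\]
With $\|\cdot\|$ denoting the $L^2$-norm, the mass and the Hamiltonian are
\begin{equation}\label{MH}
\cM(U):=\|u\|^2,\qquad
\cH(U):=\|\nabla u\|^2+\int n|u|^2\,dx+\frac12\|n\|^2+\frac12\|v\|^2 .
\end{equation}
We take the following local theory from \cite{BC,GTV,MN} for $d=2,3$ and from \cite{CHN1,CHN2} for $d=4$. Uniqueness is meant in the classes used there.

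\begin{proposition}[Local theory]\label{LWP}
Each $U_0\in\cE$ generates a unique maximal solution $U\in C(I_{\max};\cE)$, $I_{\max}=(-T_{\max}^-,T_{\max}^+)$, along which $\cM$ and $\cH$ are constant. Moreover:\\
{\rm (i)} If $U_0^j\to U_0$ in $\cE$ and $J\subset I_{\max}$ is compact, then the solutions $U^j$ exist on $J$ for large $j$ and converge to $U$ in $C(J;\cE)$.\\
{\rm (ii)} If $U_0\in H^s$ for all $s$, then $U\in C(I_{\max};H^s)$ for all $s$. We call such solutions regular.\\
{\rm (iii)} If $d\le3$, then $\|U(t)\|_{\cE}\to\infty$ as $t$ tends to a finite endpoint of $I_{\max}$.
\end{proposition}

For solutions which decay fast enough, Merle \cite{M} found the virial identity
\begin{equation}\label{virial}
\frac{d}{dt}\int x\cdot\big(\Im(\overline u\nabla u)+nv\big)\,dx=\cV(U),\qquad
\cV(U):=d\,\cH(U)-(d-2)\|\nabla u\|^2-(d-1)\|v\|^2 .
\end{equation}
The right-hand side is negative when $\cH<0$. For the nonlinear Schr\"odinger equation the integral on the left is the derivative of a positive quantity, the variance, and blowup in a finite time follows. The term $nv$ destroys this structure. For $d=2,3$, Merle deduced from a localized form of (\ref{virial}) that a radial solution with $\cH<0$ either blows up in a finite time or \emph{grows up}, that is, exists for all $t>0$ and is unbounded in $\cE$. The problem left open there is to decide whether the time of blowup is finite.

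We treat this problem in a potential well which contains all data of negative energy. For $d=2,3$, let $Q$ be the positive radial $H^1$-solution of $\Delta Q-Q+Q^3=0$ and put $m_Q:=\|Q\|^2$. Then $(e^{it}Q,-Q^2,0)$ is a standing wave of (\ref{Z}). For $d=4$, let $W(x):=(1+|x|^2/8)^{-1}$. The depth of the well at mass $M>0$ is
\[
\cB(M):=0\quad(d=2),\qquad \cB(M):=\frac{m_Q^2}{M}\quad(d=3),\qquad \cB(M):=\frac12\|\nabla W\|^2\quad(d=4).
\]
With $\cK(u):=\|\nabla u\|^2-\frac d4\|u\|_{L^4}^4$, we set
\[
PW:=\{U\in\cE\mid u\ne0,\ \cH(U)<\cB(\cM(U))\},\qquad
PW_{\pm}:=\{U\in PW\mid \pm\cK(u)>0\}.
\]
Since $\cK(u)\le\|\nabla u\|^2-\frac12\|u\|_{L^4}^4\le\cH(U)$, the set $PW_-$ contains $\{\cH<0\}$. The two sets coincide when $d=2$.

We say that $U$ is \emph{radial} if $u(Ox)=u(x)$, $n(Ox)=n(x)$ and $v(Ox)=Ov(x)$ for every orthogonal matrix $O$. For $d=3,4$, the word \emph{symmetric} will mean radial. For $d=2$, we call $U$ \emph{symmetric} if there are an integer $k\ge2$ and a complex number $c$ of modulus one such that
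\begin{equation}\label{sym}
u(O_kx)=c\,u(x),\quad n(O_kx)=n(x),\quad v(O_kx)=O_kv(x),\qquad \cM(U)<\frac{\sqrt3}{2}\,k\,m_Q,
\end{equation}
where $O_k$ is the rotation by $2\pi/k$. A radial datum of any mass satisfies (\ref{sym}) with a large $k$. By uniqueness, a solution with a symmetric datum is symmetric at all times.

Our first theorem answers the question above.

\begin{theorem}[Blowup in a finite time]\label{T1}
Assume that $d\in\{2,3,4\}$ and that $U_0\in PW_-$ is symmetric. Then the solution stays in $PW_-$, and
\[
T_{\max}^++T_{\max}^-\le T_0<\infty,
\]
where $T_0$ depends only on $d$, $\cM(U_0)$, $\cH(U_0)$ and, if $d=2$, on $k$. If $d\le 3$, then $\|\nabla u(t)\|\to\infty$ as $t\to\pm T_{\max}^{\pm}$.
\end{theorem}

Guo, Nakanishi and Wang \cite{GNW} proved that, for $d=3$, every radial solution starting in $PW_+$ is global and scatters in $\cE$. The radial dynamics in $PW$ is therefore now determined.

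\begin{corollary}[Dichotomy and instability]\label{C1}
Assume that $d=3$. A radial solution starting in $PW$ scatters in both time directions if $\cK(u_0)>0$, and blows up in a finite time in both directions otherwise. In particular, the solution with datum $(\sigma Q,-\sigma^2Q^2,0)$ blows up in a finite time for every $\sigma>1$.
\end{corollary}

The estimate behind Theorem \ref{T1} also gives information at arbitrary energy.

\begin{theorem}[Universal bound in the mean]\label{T2}
Assume that $d\in\{2,3,4\}$ and that $U$ is a symmetric solution. There is a constant $C$, depending only on $d$, $\cM$, $\cH$ and, if $d=2$, on $k$, with the following property. If $0<\tau\le1$ and $[t_0-2\tau,t_0+2\tau]\subset I_{\max}$, then
\begin{align}
\int_{t_0-\tau}^{t_0+\tau}\|v\|^2\,dt&\le C\tau^{-1} &&(d=2),\label{mean2}\\
\int_{t_0-\tau}^{t_0+\tau}\big(\|\nabla u\|^2+\|n\|^2+\|v\|^2\big)\,dt&\le C\tau^{3-2d} &&(d=3,4).\label{mean3}
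\end{align}
\end{theorem}

\begin{remark}
Near a finite blowup time we may take $\tau=(T_{\max}^+-t_0)/3$, so Theorem \ref{T2} bounds the blowup rate from above. The exponent in (\ref{mean2}) is optimal, because the self-similar solutions of \cite{GM} have $\|v(t)\|=c\,(T_{\max}^+-t)^{-1}$. We make no such claim for (\ref{mean3}).
\end{remark}

In the physical dimension the bound holds at each time, and growup is impossible.

\begin{theorem}[Absence of growup]\label{T3}
Assume that $d=3$ and that $U$ is a radial solution.\\
{\rm (i)} There is a constant $C$, depending only on $\cM$ and $\cH$, such that $\|U(t)\|_{\cE}\le C$ whenever $[t-2,t+2]\subset I_{\max}$. In particular, if $T_{\max}^+=\infty$, then $\sup_{t\ge0}\|U(t)\|_{\cE}<\infty$.\\
{\rm (ii)} If $T_{\max}^+<\infty$, then $\displaystyle\int_0^{T_{\max}^+}\|\nabla u(t)\|^2\,dt=\infty$.
\end{theorem}

The position of these results in the literature, and the origin of the tools, are as follows.
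\medskip

\noindent{\bf Notes and Comments}.
\begin{enumerate}
\item The alternative between blowup and growup for radial solutions is due to Merle \cite{M} for $\cH<0$ and $d=2,3$. It was extended to $PW_-$ by Guo, Nakanishi and Wang \cite{GNW} for $d=3$, and by Guo and Nakanishi \cite{GN} for $d=4$ (see Remark \ref{R4}). Particular solutions with a finite lifespan were constructed by Glangetas and Merle \cite{GM} for $d=2$, and by Krieger and Schmid \cite{KS} for $d=4$. To our knowledge, no such solution was known for $d=3$.

\item We follow the scheme which Akahori and Nawa \cite{AN} used in $PW_-$ for the nonlinear Schr\"odinger equation, and which has its roots in \cite{OT,N}. It has two parts. The ground state provides a negative upper bound for the virial functional. The error of localization is kept as a single functional, whose positive terms absorb the nonlinear one through a radial interpolation inequality. In \cite{AN} the contradiction then comes from the positivity of a localized variance, which we do not have.

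\item Our substitute for the variance is the following. The momentum localized to radius $R$ is at most of order $R$ times the negative terms of the virial identity. For a fixed $R$ this gives only exponential growth. However, it allows $R$ to move at a small subsonic speed, and so to vanish at both ends of a time interval. The errors are then singular at the ends, but only like a power of $R$, and we remove them with the weight $R(t)^6$. Radii adapted to the remaining time were used for blowup rates in \cite{MRS}, and high powers of a cutoff are the usual device of the test function method \cite{MP}.

\item Nguyen and Dinh \cite{ND1,ND2} recently excluded growup for radial solutions of a quadratic Schr\"odinger system and of the mass-critical fractional equation. They use a virial field which is not exactly linear near the origin, as we do for $d=2$. In their problems a fixed radius leads to a superlinear differential inequality. For (\ref{Z}) the momentum $nv$ is quadratic in the energy variables, and the inequality is only linear. Our auxiliary functional $\cL_R$ is a truncated form of a nonlocal term which also enters the virial identity of \cite{GNW}. The division of the mass by the order of a symmetry group is as in \cite{I}.

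\item Theorem \ref{T3} (i) is a counterpart of the boundedness of global solutions of Klein--Gordon equations proved by Cazenave \cite{C}. Its proof uses a Morawetz estimate in the Morrey form of \cite{PV}. The lower bounds for the blowup rate in \cite{Ma,CCS}, which need no symmetry, correspond to the exponent $1/4$ for the energy norm. For radial solutions, Theorem \ref{T3} (ii) gives every exponent below $1/2$ along a sequence of times.

\item We do not treat data without symmetry. For the cubic Schr\"odinger equation on $\R^3$, that case has recently been settled by Yang \cite{Y}.
\end{enumerate}

Section \ref{S2} deals with the potential well. The main estimate is derived in Section \ref{S3}. Theorem \ref{T1} and Corollary \ref{C1} are proved in Section \ref{S4}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S5}. Appendix \ref{SA} contains the weights and the localized identities, and Appendix \ref{SB} an inequality needed for $d=2$.
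\medskip

\noindent{\bf Notation}. We put $\rho:=|u|^2$ and $\cW(U):=\|n\|^2+\|v\|^2$. For a real symmetric matrix $A$ and $z\in\mathbb{C}^d$, we write $A[z]:=\sum_{j,l}A_{jl}\Re(\overline{z_j}z_l)$. Integrals without a domain are over $\R^d$. The symbol $\lesssim$ hides a constant depending only on $d$. For $\ep\ge0$, we use the following perturbation of $\cV$:
\begin{equation}\label{Vep}
\cV_\ep(U):=(d-\ep)\cH(U)-(d-2-2\ep)\|\nabla u\|^2 .
\end{equation}

\section{Potential well $\boldsymbol{PW}$}\label{S2}
Let $d=3,4$ and $u\ne0$, and put $a_*:=\frac{d}{d-2}\cB(\|u\|^2)$. For $d=3$, the Pohozaev identities give
\begin{equation}\label{poh}
\|\nabla Q\|^2=3m_Q,\qquad \|Q\|_{L^4}^4=4m_Q .
\end{equation}
For $d=4$, we have $\|W\|_{L^4}^4=\|\nabla W\|^2=a_*$. Hence the sharp Gagliardo--Nirenberg inequality \cite{W} for $d=3$ and the sharp Sobolev inequality \cite{T} for $d=4$ both read
\begin{equation}\label{GN}
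\frac d4\|u\|_{L^4}^4\le a_*^{1-\frac d2}\|\nabla u\|^d .
\end{equation}

\begin{lemma}\label{L21}
Assume that $d=3,4$ and $u\neq0$. If $\cK(u)\le0$, then $\|\nabla u\|^2\ge a_*$. Moreover, $PW=PW_+\cup PW_-$.
\end{lemma}
\begin{proof}[Proof of Lemma \ref{L21}]
If $\cK(u)\le0$, then $\|\nabla u\|^2\le a_*^{1-d/2}\|\nabla u\|^d$ by (\ref{GN}), which is the first claim. If $\cK(u)=0$, then
\[
\cH(U)\ge\|\nabla u\|^2-\frac12\|u\|_{L^4}^4=\frac{d-2}{d}\|\nabla u\|^2\ge\cB(\cM(U)),
\]
so that $U\notin PW$.
\end{proof}

\begin{proposition}[Invariance of $PW_-$]\label{P22}
Let $U_0\in PW_-$, and put $b:=\cB(\cM(U_0))$ and $\delta:=b-\cH(U_0)>0$. Let $\ep=0$ if $d=2$, and let $0<\ep\le\min\{\frac14,\frac{\delta}{6b}\}$ if $d=3,4$. Then
\[
U(t)\in PW_-,\qquad \cV_\ep(U(t))\le-\delta\qquad\mbox{for all $t\in I_{\max}$}.
\]
\end{proposition}
\begin{proof}[Proof of Proposition \ref{P22}]
The conservation laws keep $U(t)$ in $PW$. If $d=2$, then $PW=PW_-$ and $\cV_0=2\cH=-2\delta$. Let $d=3,4$. By Lemma \ref{L21} the continuous function $\cK(u(t))$ never vanishes. It therefore stays negative, and $\|\nabla u(t)\|^2\ge\frac{d}{d-2}b$. Consequently,
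\[
\cV_\ep(U(t))\le(d-\ep)(b-\delta)-db+\frac{2d}{d-2}\,\ep b\le-2\delta+6\ep b\le-\delta.
\qedhere
\]
\end{proof}

\begin{remark}\label{R4}
For $d=4$, the unstable region in \cite{GN} is the part of $PW$ where $\cW>\|W^2\|^2=a_*$. It is contained in $PW_-$. Indeed, put $y:=(\cW/a_*)^{1/2}>1$ and suppose that $\cK(u)>0$. Then $\frac12\|\nabla u\|^2\le\cH<\frac12a_*$, and (\ref{GN}) gives the contradiction
\[
\cH\ge(1-y)\|\nabla u\|^2+\tfrac12a_*y^2\ge a_*\big(1-y+\tfrac12y^2\big)\ge\tfrac12a_* .
\]
\end{remark}

\section{Virial estimate with a moving radius}\label{S3}
\subsection{Auxiliary functionals}
Let $\ell=2$ if $d=2$, and $\ell=4$ if $d=3,4$. For $R>0$, we define
\begin{equation}\label{weights}
\gamma:=\frac{|x|^\ell}{R^\ell+|x|^\ell},\qquad X_R:=(1-\gamma)x,\qquad \Gamma:=I-\nabla X_R,\qquad\beta:=\tr\Gamma .
\end{equation}
The matrix $\Gamma$ is symmetric. The properties of these weights are listed in Lemma \ref{LA1}. We consider two functionals,
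\[
\cP_R(U):=\int X_R\cdot\big(\Im(\overline u\nabla u)+nv\big)\,dx,\qquad
\cL_R(U):=\int v\cdot\nabla(-\Delta)^{-1}\big(1-e^{R^2\Delta}\big)n\,dx .
\]
The first is the localized momentum. The second is needed only for $d=3,4$, where it supplies the term $-\|n\|^2$ that is missing from (\ref{virial}).

In the rest of this section, $\ep=0$ if $d=2$, and $0<\ep\le\ep_*$ if $d=3,4$. The number $\ep_*=\ep_*(d)\le\frac14$ is fixed in the proof of Proposition \ref{P32}. Put $\cG_R:=\cP_R+\ep\cL_R$. By Lemma \ref{LA2}, for every solution and every positive $C^1$ function $R(t)$,
\begin{equation}\label{dG}
\frac{d}{dt}\cG_{R(t)}(U(t))=\cV-\cV^R+\ep\cJ_R+R'(t)\,\partial_R\cG_R,
\end{equation}
where
\begin{align}
\cV^R(U)&:=\int\Big\{2\Gamma[\nabla u]+\Gamma[v]+\beta\Big(n\rho+\frac{n^2}{2}-\frac{|v|^2}{2}\Big)-\frac12\rho\,\Delta\beta\Big\}\,dx,\label{VR}\\
\cJ_R(U)&:=\int v\cdot\big(1-e^{R^2\Delta}\big)v\,dx-\int(n+\rho)\big(1-e^{R^2\Delta}\big)n\,dx.\label{JR}
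\end{align}
The quantity that (\ref{dG}) will control is
\[
\cD_R(U):=\int\big\{\omega\,(|\nabla u|^2+n^2)+|v|^2\big\}\,dx,\qquad
\omega:=\begin{cases}\gamma&(d=2),\\ 1&(d=3,4).\end{cases}
\]

\subsection{Estimates at a fixed time}
\begin{lemma}\label{L31}
For all $U\in\cE$ and $R>0$, we have
\[
R^{-1}|\cG_R|+|\partial_R\cG_R|\le6\big(\cD_R+\sqrt{\cM\,\cD_R}\,\big).
\]
\end{lemma}
\begin{proof}[Proof of Lemma \ref{L31}]
By (\ref{A3}) and the Schwarz inequality,
\[
R^{-1}|\cP_R|+|\partial_R\cP_R|\le5\int\sqrt\omega\,\big(|u||\nabla u|+|n||v|\big)\,dx\le5\big(\sqrt{\cM\,\cD_R}+\cD_R\big).
\]
This suffices for $d=2$. The symbol in $\cL_R$ has modulus $|\xi|^{-1}(1-e^{-R^2|\xi|^2})\le R$, and its derivative in $R$ has modulus $2R|\xi|e^{-R^2|\xi|^2}\le1$. For $d=3,4$, we thus have $R^{-1}|\cL_R|+|\partial_R\cL_R|\le2\|n\|\|v\|\le\cD_R$.
\end{proof}

\begin{proposition}\label{P32}
Let $U\in\cE$ be symmetric. There are $\lambda\in(0,1)$ and $C>0$, depending only on $d$, $\ep$, $\cM(U)$ and, if $d=2$, on $k$, such that
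\begin{equation}\label{static}
\cV-\cV^R+\ep\cJ_R\le\cV_\ep-\lambda\cD_R+C\big(R^{-2}+R^{-2(d-1)}\big)\qquad\mbox{for all $R>0$}.
\end{equation}
\end{proposition}
\begin{proof}[Proof of Proposition \ref{P32}]
We collect the terms containing $v$ in $\cV-\cV^R$. By (\ref{A1}) and (\ref{A2}),
\begin{equation}\label{first}
\cV-\cV^R\le d\,\cH-(d-2)\|\nabla u\|^2-\frac34\|v\|^2-\cN+CR^{-2},
\end{equation}
where
\[
\cN:=\int\Big\{2\Gamma[\nabla u]+\beta\Big(n\rho+\frac{n^2}{2}\Big)\Big\}\,dx .
\]

\noindent{\it Step 1: the case $d=2$.} Lemma \ref{LB} provides $\theta\in(0,\frac12]$ such that
\[
\frac12\int\beta\rho^2\,dx\le2(1-\theta)^2\int\Gamma[\nabla u]\,dx+CR^{-2}.
\]
We combine this with $n\rho\ge-\frac{1-\theta}{2}n^2-\frac{1}{2(1-\theta)}\rho^2$ and (\ref{A1}) to get
\[
\cN\ge2\theta\int\Gamma[\nabla u]\,dx+\frac\theta2\int\beta n^2\,dx-CR^{-2}
\ge\theta\int\gamma\,(|\nabla u|^2+n^2)\,dx-CR^{-2}.
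\]
In view of (\ref{first}), this is (\ref{static}) with $\lambda=\theta$.
\medskip

\noindent{\it Step 2: the term $\cN$ for $d=3,4$.} From $n\rho\ge-\frac14n^2-\rho^2$ and (\ref{A1}), we have
\[
\cN\ge\frac12\int\gamma n^2\,dx-8\int\gamma\rho^2\,dx .
\]
The radial inequality of Strauss \cite{S}, $|x|^{d-1}\rho(x)\lesssim\|u\|\|\nabla u\|$, and the bound $\gamma\le(|x|/R)^{d-1}$ show that
\[
8\int\gamma\rho^2\,dx\le CR^{-(d-1)}\|\nabla u\|\le\frac\ep2\|\nabla u\|^2+CR^{-2(d-1)} .
\]
Hence (\ref{first}) becomes
\begin{equation}\label{second}
\cV-\cV^R\le d\,\cH-\Big(d-2-\frac\ep2\Big)\|\nabla u\|^2-\frac34\|v\|^2-\frac12\int\gamma n^2\,dx+C\big(R^{-2}+R^{-2(d-1)}\big).
\end{equation}

\noindent{\it Step 3: the term $\cJ_R$ for $d=3,4$.} We use (\ref{MH}) to eliminate $\int n\rho\,dx$ from (\ref{JR}). This gives
\[
\cJ_R\le\|\nabla u\|^2+\frac32\|v\|^2-\frac12\|n\|^2-\cH+\int n\,e^{R^2\Delta}\rho\,dx+\big\|e^{R^2\Delta/2}n\big\|^2 .
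\]
Since $\|e^{R^2\Delta}\rho\|\lesssim R^{-d/2}\cM$, the remaining integral is at most $\frac18\|n\|^2+CR^{-d}$. To treat the last term, let $\sigma>0$ and write $n=n_1+n_2$, where $n_1$ is the restriction of $n$ to $\{|x|\le\sigma R\}$. Then
\[
\big\|e^{R^2\Delta/2}n_1\big\|\lesssim R^{-\frac d2}\|n_1\|_{L^1}\lesssim\sigma^{\frac d2}\|n\|,\qquad
\big\|e^{R^2\Delta/2}n_2\big\|^2\le\|n_2\|^2\le(1+\sigma^{-4})\int\gamma n^2\,dx .
\]
Taking $\sigma=\sigma(d)$ small, we find $C_1=C_1(d)$ such that
\begin{equation}\label{third}
\cJ_R\le\|\nabla u\|^2+\frac32\|v\|^2-\frac14\|n\|^2-\cH+C_1\int\gamma n^2\,dx+CR^{-d}.
\end{equation}
Put $\ep_*:=\min\{\frac14,\frac1{2C_1}\}$, and add $\ep$ times (\ref{third}) to (\ref{second}). The coefficient of $\int\gamma n^2\,dx$ is then nonpositive, and $2R^{-d}\le R^{-2}+R^{-2(d-1)}$. Therefore
\[
\cV-\cV^R+\ep\cJ_R\le\cV_\ep-\frac\ep2\|\nabla u\|^2-\frac\ep4\|n\|^2-\frac38\|v\|^2+C\big(R^{-2}+R^{-2(d-1)}\big),
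\]
and (\ref{static}) holds with $\lambda=\ep/4$.
\end{proof}

\subsection{Integration in time}
The next estimate contains no boundary terms. The solution enters its right-hand side only through the mass.

\begin{proposition}[Main estimate]\label{P33}
Let $U$ be a symmetric solution, and let $\lambda$ be as in Proposition \ref{P32}. Assume that $[t_0-T,t_0+T]\subset I_{\max}$ and $0<\kappa\le\kappa_0:=\lambda/144$. Put
\[
\varphi(t):=1-\frac{(t-t_0)^2}{T^2},\qquad R(t):=\frac{\kappa T}{2}\,\varphi(t).
\]
Then
\begin{equation}\label{main}
\frac1T\int_{t_0-T}^{t_0+T}\varphi(t)^6\Big\{\frac\lambda2\cD_{R(t)}(U(t))-\cV_\ep(U(t))\Big\}\,dt
\le C\Big\{\kappa^2+(\kappa T)^{-2}+(\kappa T)^{-2(d-1)}\Big\},
\end{equation}
where $C$ depends only on $d$, $\ep$, $\cM$ and, if $d=2$, on $k$.
\end{proposition}
\begin{proof}[Proof of Proposition \ref{P33}]
For $|t-t_0|<T$, we have $R>0$ and $|R'|\le\kappa$. By (\ref{dG}),
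\[
\frac{d}{dt}\big(R^6\cG_R\big)=R^6\Big\{\cV-\cV^R+\ep\cJ_R+R'\big(\partial_R\cG_R+6R^{-1}\cG_R\big)\Big\}.
\]
Lemma \ref{L31} and the choice of $\kappa_0$ yield
\[
\big|R'\big(\partial_R\cG_R+6R^{-1}\cG_R\big)\big|\le36\kappa\big(\cD_R+\sqrt{\cM\,\cD_R}\,\big)\le\frac\lambda2\cD_R+\frac{(36\kappa)^2}{\lambda}\cM .
\]
Together with Proposition \ref{P32}, this gives
\begin{equation}\label{diff}
\frac{d}{dt}\big(R^6\cG_R\big)\le R^6\Big(\cV_\ep-\frac\lambda2\cD_R\Big)+C\big(\kappa^2R^6+R^4+R^{8-2d}\big).
\end{equation}
The solution is bounded in $\cE$ on the compact interval $[t_0-T,t_0+T]$, and $8-2d\ge0$. Hence the right-hand side of (\ref{diff}) is bounded there. Moreover, $R^6\cG_R\to0$ as $t\to t_0\pm T$ by Lemma \ref{L31}. We integrate (\ref{diff}), use $R\le\kappa T/2$ in the last three terms, and divide by $T(\kappa T/2)^6$. The result is (\ref{main}).
\end{proof}

\section{Analysis on $\boldsymbol{PW_-}$}\label{S4}
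\begin{proof}[Proof of Theorem \ref{T1}]
Let $b$ and $\delta$ be as in Proposition \ref{P22}. We take $\ep=0$ if $d=2$, and $\ep=\min\{\ep_*,\frac\delta{6b}\}$ if $d=3,4$. By that proposition, $U(t)\in PW_-$ and $-\cV_\ep(U(t))\ge\delta$ on $I_{\max}$.

Suppose that $I_{\max}$ contains a compact interval of length $2T$, with $T\ge\kappa_0^{-2}>1$. We apply Proposition \ref{P33} with $\kappa=T^{-1/2}$. Since $\cD_R\ge0$,
\[
\delta\int_{-1}^1(1-s^2)^6\,ds\le C\big(2T^{-1}+T^{-(d-1)}\big)\le\frac{3C}{T}.
\]
Thus $T$ is bounded by a number depending only on $d$, $\cM$, $\cH$ and, if $d=2$, on $k$. This proves the bound for the length of $I_{\max}$.

Finally, let $d\le3$. By (\ref{MH}), we have $\frac14\|n\|^2+\frac12\|v\|^2\le\cH+\|u\|_{L^4}^4$, so that $\|U\|_{\cE}$ is controlled by $\cM$, $\cH$ and $\|\nabla u\|$. The last claim now follows from Proposition \ref{LWP} (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
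The dichotomy follows from Lemma \ref{L21}, Theorem \ref{T1} and the scattering theorem of \cite{GNW} quoted in the introduction. For $U_0=(\sigma Q,-\sigma^2Q^2,0)$ with $\sigma>1$, the identities (\ref{poh}) give
\[
\cM(U_0)\cH(U_0)=(3\sigma^4-2\sigma^6)\,m_Q^2<m_Q^2,\qquad\cK(\sigma Q)=3(\sigma^2-\sigma^4)\,m_Q<0 .
\]
Hence $U_0\in PW_-$.
\end{proof}

\section{Analysis at arbitrary energy}\label{S5}
\begin{proof}[Proof of Theorem \ref{T2}]
We apply Proposition \ref{P33} with $T=2\tau$ and $\kappa=\kappa_0$, taking $\ep=\ep_*$ if $d=3,4$. By (\ref{Vep}), $\cV_\ep\le d\,|\cH|$. Also, $\varphi\ge\frac34$ for $|t-t_0|\le\tau$. Since $\tau\le1$, we obtain
\[
\frac1\tau\int_{t_0-\tau}^{t_0+\tau}\cD_{R(t)}(U(t))\,dt\le C\tau^{-2(d-1)} .
\]
The definition of $\cD_R$ gives (\ref{mean2}) and (\ref{mean3}).
\end{proof}

To pass from (\ref{mean3}) to a bound at each time, we show that the wave energy can grow by a fixed factor only at a fixed cost in $\int\|\nabla u\|^2\,dt$. First note that, for $d=3$, (\ref{MH}) and (\ref{GN}) give $\|\nabla u\|^2\le|\cH|+C\,\cW^{1/2}\cM^{1/4}\|\nabla u\|^{3/2}$. By the Young inequality,
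\begin{equation}\label{kin}
\|\nabla u\|^2\lesssim|\cH|+\cM\,\cW^2 .
\end{equation}

\begin{proposition}[Growth of the wave energy]\label{P51}
Assume that $d=3$ and that $U$ is a radial solution. There is a constant $C$, depending only on upper bounds for $\cM$ and $|\cH|$, such that for every compact interval $J\subset I_{\max}$,
\begin{equation}\label{growth}
\max_J\,(1+\cW)\le4\exp\Big(C\int_J\|\nabla u\|^2\,dt\Big)\,\min_J\,(1+\cW).
\end{equation}
\end{proposition}
\begin{proof}[Proof of Proposition \ref{P51}]
By Proposition \ref{LWP}, applied to radial mollifications of the datum, we may assume that $U$ is regular. Put
\[
A:=\int_J\|\nabla u\|^2\,dt,\qquad Y:=\int_J\|\nabla\rho\|\,dt<\infty,\qquad\Lambda:=\max_J\,(1+\cW).
\]
The last two equations of (\ref{Z}) give $\frac{d}{dt}\cW=-2\int v\cdot\nabla\rho\,dx$. Hence
\begin{equation}\label{osc}
\sqrt\Lambda\le\min_J\sqrt{1+\cW}+Y .
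\end{equation}

\noindent{\it Step 1: a Morawetz estimate.} For $r>0$, let $h(x):=(r^2+|x|^2)^{1/2}$. In three dimensions,
\[
|\nabla h|\le1,\qquad\nabla^2h\ge\frac{r^2}{h^3}\,I,\qquad0\le\Delta h\le\frac{3}{|x|},\qquad-\Delta^2h=\frac{15r^4}{h^7}.
\]
We multiply (\ref{mom1}) by $\nabla h$ and integrate:
\[
\frac{d}{dt}\int\nabla h\cdot\Im(\overline u\nabla u)\,dx=\int\Big\{2\nabla^2h[\nabla u]-\frac12\rho\,\Delta^2h\Big\}\,dx+\int n\,(\nabla h\cdot\nabla\rho+\rho\,\Delta h)\,dx .
\]
By the Hardy inequality $\|\rho/|x|\|\le2\|\nabla\rho\|$, the last integral is at most $7\|n\|\|\nabla\rho\|$ in modulus. By (\ref{kin}), we have $\|u\|\|\nabla u\|\le C\Lambda$ on $J$. Integration over $J$ therefore gives, for all $r>0$,
\begin{equation}\label{mor}
\int_J\int_{|x|\le r}\Big(\frac{|\nabla u|^2}{r}+\frac{\rho}{r^3}\Big)\,dx\,dt\le CZ,\qquad Z:=\Lambda+\sqrt\Lambda\,Y .
\end{equation}

\noindent{\it Step 2: summation over shells.} For $j\in\mathbb{Z}$, put
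\[
S_j:=\{2^{j-1}<|x|\le2^j\},\qquad\alpha_j(t):=\int_{S_j}\Big(|\nabla u|^2+\frac{\rho}{|x|^2}\Big)\,dx .
\]
Since $u$ is radial, the one-dimensional Sobolev inequality gives $\sup_{S_j}\rho\lesssim2^{-j}\alpha_j$. Hence
\[
\|\nabla\rho\|_{L^2(S_j)}\le2\sup_{S_j}|u|\;\|\nabla u\|_{L^2(S_j)}\lesssim2^{-j/2}\alpha_j .
\]
The Hardy inequality gives $\int_J\alpha_j\,dt\le5A$, and (\ref{mor}) gives $\int_J\alpha_j\,dt\le C2^jZ$. It follows that
\[
Y\le C\sum_{j\in\mathbb{Z}}\min\big\{2^{j/2}Z,\ 2^{-j/2}A\big\}\le C\sqrt{AZ}.
\]
In other words, $Y^2\le CA(\Lambda+\sqrt\Lambda\,Y)$. Since $Y$ is finite, we conclude that
\begin{equation}\label{Yb}
Y\le C(\sqrt A+A)\sqrt\Lambda .
\end{equation}

\noindent{\it Step 3: iteration.} By (\ref{Yb}) there is $c>0$, with the same dependence as $C$, such that $A\le c$ implies $Y\le\frac12\sqrt\Lambda$. In this case (\ref{osc}) gives $\Lambda\le4\min_J(1+\cW)$. A general $J$ is a union of at most $1+A/c$ consecutive intervals, on each of which the integral of $\|\nabla u\|^2$ is at most $c$. Multiplying the estimates for these intervals, we obtain (\ref{growth}).
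\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(i) Let $[t-2,t+2]\subset I_{\max}$ and $J:=[t-1,t+1]$. Theorem \ref{T2} with $\tau=1$ bounds both $\int_J\|\nabla u\|^2\,dt$ and $\min_J\cW$ in terms of $\cM$ and $\cH$. Proposition \ref{P51} then bounds $\cW(U(t))$, and (\ref{kin}) bounds $\|\nabla u(t)\|$. If $T_{\max}^+=\infty$, this applies to all $t\ge2$, while $U$ is bounded on $[0,2]$ by continuity.

(ii) If the integral were finite, Proposition \ref{P51} and (\ref{kin}) would bound $U$ in $\cE$ on $[0,T_{\max}^+)$. This contradicts Proposition \ref{LWP} (iii).
\end{proof}

\appendix
\section{Generalized virial identity}\label{SA}
Put $s:=|x|/R$. From (\ref{weights}), we have $x\cdot\nabla\gamma=-R\,\partial_R\gamma=\ell\gamma(1-\gamma)$. Hence
\begin{equation}\label{A0}
\Gamma=\gamma\Big(I+\ell(1-\gamma)\frac{x\otimes x}{|x|^2}\Big),\qquad\beta=\gamma\big(d+\ell(1-\gamma)\big).
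\end{equation}

\begin{lemma}\label{LA1}
For all $R>0$, we have
\begin{gather}
\Gamma\ge\gamma I,\qquad d\gamma\le\beta\le8\gamma,\qquad|\Delta\beta|\lesssim R^{-2},\label{A1}\\
\frac\beta2-\gamma-(d-1)\le-\frac34,\label{A2}\\
R^{-1}|X_R|+|\partial_RX_R|\le5\sqrt\omega .\label{A3}
\end{gather}
\end{lemma}
\begin{proof}[Proof of Lemma \ref{LA1}]
The first two claims in (\ref{A1}) follow from (\ref{A0}). The third holds because $\beta$ is a smooth function of $x/R$ with bounded derivatives. The left-hand side of (\ref{A2}) equals
\[
\Big(\frac d2-1\Big)\gamma+\frac\ell2\gamma(1-\gamma)-(d-1)\le\frac\ell8-\frac d2\le-\frac34 .
\]
Finally, the left-hand side of (\ref{A3}) equals $(1+\ell\gamma)\,s/(1+s^\ell)$. The quotient $s/(1+s^\ell)$ is at most $1$, and for $\ell=2$ its square is $\gamma(1-\gamma)\le\gamma$.
\end{proof}

\begin{lemma}[Generalized virial identity]\label{LA2}
Let $U$ be any solution, and let $R(t)$ be a positive $C^1$ function on a subinterval of $I_{\max}$. Then, on that interval,
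\[
\frac{d}{dt}\cP_R(U)=\cV-\cV^R+R'\,\partial_R\cP_R,\qquad\frac{d}{dt}\cL_R(U)=\cJ_R+R'\,\partial_R\cL_R .
\]
\end{lemma}
\begin{proof}[Proof of Lemma \ref{LA2}]
Since $H^1\subset L^4$, all the functionals involved are continuous in $(R,U)\in(0,\infty)\times\cE$. By Proposition \ref{LWP}, it suffices to prove the identities for regular solutions, and then to pass to the limit in their integrated form.

We sum over repeated indices. The first equation of (\ref{Z}) gives
\begin{equation}\label{mom1}
\partial_t\Im(\overline u\,\partial_lu)=-\partial_j\Big\{2\Re(\partial_j\overline u\,\partial_lu)-\frac12\partial_j\partial_l\rho\Big\}-\rho\,\partial_ln .
\end{equation}
The other two equations, together with $\partial_jv_l=\partial_lv_j$, give
\[
\partial_t(nv_l)=-\partial_j(v_jv_l)+\frac12\partial_l\big(|v|^2-n^2\big)-n\,\partial_l\rho .
\]
In the sum of these identities the coupling terms form $-\partial_l(n\rho)$. We multiply the sum by the $l$-th component of $X_R$ and integrate by parts:
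\[
\frac{d}{dt}\cP_R-R'\partial_R\cP_R=\int\Big\{2\nabla X_R[\nabla u]+\nabla X_R[v]+\dv X_R\Big(n\rho+\frac{n^2}2-\frac{|v|^2}2\Big)-\frac12\rho\,\Delta\dv X_R\Big\}\,dx .
\]
Now insert $\nabla X_R=I-\Gamma$ and $\dv X_R=d-\beta$. The terms containing $\Gamma$ or $\beta$ form $-\cV^R$. By (\ref{MH}), the others add up to
\[
2\|\nabla u\|^2+\|v\|^2+d\big(\cH-\|\nabla u\|^2-\|v\|^2\big)=\cV .
\]

For the second identity, let $L:=(-\Delta)^{-1}(1-e^{R^2\Delta})$. Then
\[
\frac{d}{dt}\cL_R-R'\partial_R\cL_R=-\int\nabla(n+\rho)\cdot\nabla Ln\,dx+\int(\dv v)\,L\dv v\,dx .
\]
This equals $\cJ_R$, because $-\Delta L=1-e^{R^2\Delta}$ and $|\xi\cdot\widehat v|=|\xi||\widehat v|$ for a curl-free field.
\end{proof}

\section{A weighted Gagliardo--Nirenberg inequality}\label{SB}
\begin{lemma}\label{LB}
Assume that $d=2$, $k\ge2$ and $0\le M<\frac{\sqrt3}{2}k\,m_Q$. There are $\theta\in(0,\frac12]$ and $C>0$, depending only on $k$ and $M$, with the following property. If $u\in H^1(\R^2)$, $\|u\|^2=M$ and $|u(O_kx)|=|u(x)|$, then
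\[
\frac12\int\beta\rho^2\,dx\le2(1-\theta)^2\int\Gamma[\nabla u]\,dx+CR^{-2}\qquad\mbox{for all $R>0$}.
\]
\end{lemma}
\begin{proof}[Proof of Lemma \ref{LB}]
Put $\mu:=2M/(\sqrt3\,k\,m_Q)<1$. The sharp inequality of Weinstein \cite{W} reads $\|f\|_{L^4}^4\le2m_Q^{-1}\|f\|^2\|\nabla f\|^2$. For a constant positive definite matrix $A$, the substitution $x=A^{1/2}x'$ turns it into
\[
\|f\|_{L^4}^4\le\frac{2\|f\|^2}{m_Q\sqrt{\det A}}\int A[\nabla f]\,dx .
\]
Let $y\ne0$. By (\ref{A0}), the ratio of the eigenvalues of $\Gamma(y)$ lies between $1$ and $3$. Hence $\beta(y)\le\frac4{\sqrt3}\sqrt{\det\Gamma(y)}$, and so
\begin{equation}\label{B1}
\frac12\beta(y)\|f\|_{L^4}^4\le2\mu\int\Gamma(y)[\nabla f]\,dx\qquad\mbox{whenever $\|f\|^2\le M/k$}.
\end{equation}

Let $\chi$ be a nonzero smooth radial function supported in the unit ball, with $0\le\chi\le1$, and let $0<\sigma\le1/k$. Both will be chosen below. Put
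\[
B_y:=\{x\mid|x-y|\le\sigma|y|\},\qquad\chi_y(x):=\chi\Big(\frac{x-y}{\sigma|y|}\Big).
\]
The $k$ images of $B_y$ under the powers of $O_k$ are disjoint. Hence $\|\chi_yu\|^2\le M/k$, and (\ref{B1}) applies to $f=\chi_yu$.

Next, $|\nabla\log\gamma|\le2/|x|$. The second factor of $\Gamma$ in (\ref{A0}) is at least $I$, and its gradient is $O(1/|x|)$. Thus there is an absolute constant $C_0$ such that
\[
\beta(x)\le(1+C_0\sigma)\beta(y),\qquad\Gamma(y)\le(1+C_0\sigma)\Gamma(x)\qquad\mbox{for $x\in B_y$}.
\]
Moreover, $\Gamma(y)\le3|y|^2R^{-2}I$ and $|\nabla\chi_y|\le C_{\chi,\sigma}/|y|$. Therefore
\[
\Gamma(y)[\nabla(\chi_yu)]\le(1+\sigma)\chi_y^2\,\Gamma(y)[\nabla u]+C_{\chi,\sigma}R^{-2}\rho\,1_{B_y}.
\]
Inserting these bounds into (\ref{B1}), we obtain
\begin{equation}\label{B2}
\frac12\int\chi_y^4\beta\rho^2\,dx\le2\mu(1+\sigma)(1+C_0\sigma)^2\int\chi_y^2\,\Gamma[\nabla u]\,dx+C_{\chi,\sigma}R^{-2}\int_{B_y}\rho\,dx .
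\end{equation}

We integrate (\ref{B2}) with respect to $(\sigma|y|)^{-2}dy$. This measure is invariant under rotations and dilations. Hence
\[
c_p(\sigma):=\int\chi_y(x)^p\,\frac{dy}{(\sigma|y|)^2}
\]
does not depend on $x\ne0$. Taking $|x|=1$ and $y=x-\sigma z$, we see that $c_p(\sigma)\to\int\chi^p\,dz$ as $\sigma\to0$. For the same reason, the measure of $\{y\mid x\in B_y\}$ is finite and independent of $x\neq0$. Thus
\[
\frac12\int\beta\rho^2\,dx\le2\mu'\int\Gamma[\nabla u]\,dx+C_{\chi,\sigma}MR^{-2},\qquad
\mu':=\mu(1+\sigma)(1+C_0\sigma)^2\,\frac{c_2(\sigma)}{c_4(\sigma)} .
\]
We choose $\chi$ so close to the indicator function of the unit ball that $\mu\int\chi^2<\int\chi^4$, and then $\sigma$ so small that $\mu'<1$. Any $\theta\in(0,\frac12]$ with $(1-\theta)^2\ge\mu'$ has the required property.
\end{proof}

\end{document}
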